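# Rank, minimal growth and isomorphism rigidity of random groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a Gromov random group on $m$ generators at any density $0<d<1/2$. We prove that $G$ has rank $\rho=\lceil((2m-1)^{1-d}+1)/2\rceil$ and that all its subgroups of smaller rank are free. Its minimal growth rate, taken over all generating sets, tends to $2\rho-1$. We also prove that every isomorphism between random groups is a relabelling of the generators followed by a conjugation. In particular, among generic presentations the group determines $m$, $d$ and the relator length, and $\mathrm{Out}(G)$ is trivial.

## 1. Introduction

Fix $m\ge2$ and $0<d<1/2$. Let $F$ be the free group on $A=\{a_1,\dots,a_m\}$ and put $q=2m-1$. Let $R=(r_i)$ consist of $\lfloor q^{d\ell}\rfloor$ independent, uniformly random, cyclically reduced words of length $\ell$, and let $G=\langle A\mid R\rangle$. "A.a.s." means with probability tending to $1$ as $\ell\to\infty$.

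For a finite generating set $S$, let $\omega(G,S)=\lim_n|B_S(n)|^{1/n}$. Answering a question of Grigorchuk and de la Harpe [GH], Ollivier [O1] proved that $\omega(G,A)\to2m-1$. That theorem concerns the presentation. The corresponding invariant of the group is $\omega(G)=\inf_S\omega(G,S)$. To compute it one must control all generating sets, and in particular the *rank* of $G$, its least number of generators. Put
$$\rho=\Big\lceil\frac{q^{1-d}+1}{2}\Big\rceil,\qquad\text{so that}\quad 2\rho-3<q^{1-d}\le2\rho-1\quad\text{and}\quad2\le\rho\le m.$$
In the next two statements, $C$ depends only on $m$ and $d$.

**Theorem A.** *A.a.s. $G$ has rank exactly $\rho$, and every subgroup generated by fewer than $\rho$ elements is free and quasiconvex. The $\rho$-tuples generating non-free subgroups form at most $C$ classes up to Nielsen equivalence and conjugation.*

**Theorem B.** *A.a.s.*
$$2\rho-1-C\ell^{-1/2}\le\omega(G)\le2\rho-1.$$
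*Moreover, for every finite set $S$ generating a non-free subgroup and every finite $V\subset G$,*
$$|V\cup VS^{\pm1}|\ge(2\rho-1-C\ell^{-1/2})|V|.$$

A *relabelling* is a bijection $A^{\pm1}\to A'^{\pm1}$ commuting with inversion.

**Theorem C.** *Fix parameters $(m,d)$ and $(m',d')$. There are sets of presentations $\mathcal P_\ell$ and $\mathcal P'_{\ell'}$ in the two models, of probability tending to $1$, with the following property. If $\phi:G\to G'$ is an isomorphism between groups presented by members of $\mathcal P_\ell$ and $\mathcal P'_{\ell'}$, then $(m,d,\ell)=(m',d',\ell')$, and $\phi$ is induced by a relabelling followed by a conjugation. Moreover, a.a.s. $\mathrm{Out}(G)=1$.*

The two presentations in Theorem C need not be independent.

### Previous results

*Rank and free subgroups.* Gromov [G2, §1.9] raised the problem of non-free subgroups of random groups. For a fixed number of relators, Arzhantseva and Ol'shanskii [AO] showed that generically all $(m-1)$-generated subgroups are free. Kapovich and Schupp [KS1] extended this, and Nielsen uniqueness, to very small densities. Tsai [T1] obtained freeness for $d<1/(120m^2\ln 2m)$.

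Tsai [T2] also discovered the threshold $d_k=\min\{\frac12,1-\log_q(2k-1)\}$. Above it, $a_1,\dots,a_k$ generate $G$. Below it, the subgroups given by Stallings graphs of rank at most $k$ with at most $(d_k-d)\ell/5$ edges are free. A lower bound on the rank requires treating generators of arbitrary length, as Theorem A does.

*Growth.* Koubi [Ko] proved that $\omega(G)>1$ for non-elementary hyperbolic groups. I know of no earlier determination of the limit of $\omega(G)$ at any positive density.

*Rigidity.* Isomorphism rigidity was proved for generic one-relator groups by Kapovich, Schupp and Shpilrain [KSS], and for quotients of the modular group in [KS2]. Kapovich [K] recently proved it for any fixed number of relators. At all densities, $\mathrm{Out}(G)$ was known to be finite [DGP].

### Method

Small cancellation fails at large densities, so we work with non-planar 2-complexes. A counting argument shows that a complex with boundedly many faces has many free edges, unless it contains a small subgraph of rank $\rho$. The key step (§4) is a continuity argument along Stallings folds, which prevents such a subgraph from appearing. A bootstrap (§5) then removes the bound on the number of faces.

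The treatment of repeated relators in Lemma 1 is Ollivier's [O4]; see [Od] for non-planar versions. Lemma 3 adapts [T2]. Folding and collapsing 2-complexes to prove freeness appears in [LW]. Proposition 8 uses the move of [AO] and is in the spirit of [KW].

## 2. Conventions and quoted results

Fix $h$ with $\max\{\frac12,\log_q(2\rho-3)\}<h<1-d$, and put
$$\beta=\tfrac12-d,\qquad\tau=\tfrac12(1-d-h),\qquad s=\ell^{2/3}.$$
The length $\ell$ is always large. The letters $C,c$ denote positive constants independent of $\ell$.

Graphs have edges labelled by $A^{\pm1}$ and are finite, apart from Cayley graphs. We write $e(\Gamma)$ for the number of edges and $b_1(\Gamma)$ for the rank. A path is *reduced* if it does not backtrack. An *arc* is a path without repeated edges whose interior vertices have degree $2$. A *fold* identifies two edges with the same initial vertex and label [St]. The *core graph* of a subgroup of $F$ is the folded graph without leaves that represents its conjugacy class.

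Let $\mathcal C$ be the Cayley graph of $(G,A)$. We often identify a labelled path $p$ with a lift to $\mathcal C$. Its length is $|p|$, and the distance in $\mathcal C$ between its endpoints is $\|p\|$.

We use four known results.

**(Q1)** [G1, O2, O3] A.a.s. $G$ is torsion-free and its presentation is aspherical. Every word of length $n$ that is trivial in $G$ is a product of at most $n/\beta\ell$ conjugates of relators and their inverses. In particular $\mathcal C$ has girth at least $\beta\ell$. Also $\mathcal C$ is $\delta$-hyperbolic with $\delta=\delta_0\ell$ and $\delta_0=\delta_0(d)$.

We take $\delta_0$ to be an integer, large enough that triangles are $\delta$-slim (measured between vertices) and that Gromov products satisfy $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$.

**(Q2)** [CDP, Ch. 3] For each $\lambda$ there is $C$ such that the following holds in any $\delta$-hyperbolic graph. If all subpaths $u$ of $p$ of length at most $C\delta$ satisfy $|u|\le\lambda\|u\|$, then all subpaths satisfy $|u|\le C\|u\|$. Two such bi-infinite paths at finite Hausdorff distance are at Hausdorff distance at most $C\delta$.

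**(Q3)** (Bounded cancellation [BFH, Lemma 3.1].) Let $\psi:F(B)\to F$ be injective and put $\Lambda=\sum_{b\in B}|\psi(b)|$. If $v\in[u,w]$ in the Cayley tree of $F(B)$, then $\psi(v)$ lies within $\Lambda$ of $[\psi(u),\psi(w)]$.

**(Q4)** [KKS] Let $\Psi\in\mathrm{Aut}(F)$ and let $w$ be a random reduced word of length $n$. Then $|\Psi(w)|/n$ converges in probability to a number $\lambda(\Psi)\ge1$. Equality holds only if $\Psi$ is a relabelling followed by a conjugation.

## 3. Counting

A *complex* $X$ is a graph with $|X|$ faces attached. Each face $f$ has a type $i$ and is attached along a based closed path labelled $r_i$. Its *sides* $(f,1),\dots,(f,\ell)$ lie over the successive edges of this path. An edge is *free* if exactly one side lies over it. The complex is *reduced* if, for distinct faces $f,f'$ of the same type, $(f,t)$ and $(f',t)$ never lie over the same edge. Subcomplexes of the Cayley complex are reduced.

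A *language* is a set of words closed under subwords and inversion. It may depend on $\ell$, but not on $R$.

Fix a language $\mathcal L$ and $0<\theta\le1$. An *$N$-decomposition* of $X$ cuts the attaching paths into at most $N$ segments in total, and groups the segments into classes. The segments in a class must trace the same path of $X$, up to orientation. The *weight* of a class is the length of that path, multiplied by $\theta$ if its label lies in $\mathcal L$.

**Lemma 1.** *Given $K$ and $\varepsilon>0$, there is $\eta>0$ with the following property. Suppose that $\mathcal L$ has at most $Dq^{\theta n}$ words of each length $n\le\ell$, where $D\geq1$ and $N\log(D\ell)\le\eta\ell$. Then, with probability at least $1-q^{-\varepsilon\ell/2}$, every $N$-decomposition of every reduced complex $X$ with $|X|\le K$ has total weight at least $(1-d-\varepsilon)\ell|X|$.*

*Proof.* List the types $i_1,\dots,i_n$ occurring in $X$ so that their multiplicities satisfy $\mu_1\ge\dots\ge\mu_n$. Each segment occupies an interval of the word $w=r_{i_1}\cdots r_{i_n}$.

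Two segments in one class are matched by a translation or a reflection of positions in $w$. A translation is nonzero because $X$ is reduced. For a reflection the two intervals are disjoint, since their overlap would be a reduced word equal to its inverse. Call the leftmost segment of a class its *leader*. Every letter of any other segment is then determined by a strictly earlier letter of $w$.

Cut $w$ at all endpoints of segments, obtaining at most $N$ cells. Call a cell *copied* if it lies in a segment that is not a leader, and give it cost $0$. Any other cell costs its length, multiplied by $\theta$ if its label lies in $\mathcal L$. Let $\kappa_j$ be the total cost of the cells in $r_{i_j}$. An uncopied cell of $r_{i_j}$ lies in $\mu_j$ leaders, so the total weight is at least $\sum\mu_j\kappa_j$.

To describe $r_{i_1}\cdots r_{i_j}$, it suffices to give the lengths and kinds of its cells, the source and orientation of each copied cell, and the labels of the other cells. Hence, over all $j\le K$, the number of words having such a description of cost at most $\kappa$ is at most
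$$(CK\ell)^{2N}(2D)^Nq^\kappa\le q^{\kappa+\varepsilon\ell/4}$$
if $\eta$ is small. There are at least $q^\ell$ cyclically reduced words of length $\ell$. So a given $j$-tuple occurs in $R$, with distinct indices, with probability at most $q^{(d-1)\ell j}$. By a union bound, with the stated probability we always have $\kappa_1+\dots+\kappa_j\ge(1-d-\varepsilon)\ell j$. Setting $\mu_{n+1}=0$, we get
$$\sum_j\mu_j\kappa_j=\sum_j(\mu_j-\mu_{j+1})(\kappa_1+\dots+\kappa_j)\ge(1-d-\varepsilon)\ell|X|.\qquad\square$$

Call $\mathcal L$ *$(\theta,\eta)$-thin* if it has at most $q^{\theta n+\eta\ell}$ words of each length $n\le\ell$. For a set $W$ of faces of the Cayley complex, let $E(W)$ be the set of their edges and let $\partial W$ be the boundary mod $2$. We identify chains mod $2$ with sets. By (Q1), the chain of a closed path of length $n$ in $\mathcal C$ equals $\partial W$ for some $W$ with $|W|\le n/\beta\ell$.

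**Lemma 2.** *Given $K$ and $\varepsilon$, there is $\eta>0$ such that for each $(\theta,\eta)$-thin language $\mathcal L$ the following holds a.a.s. Let $|W|\le K$. Let $Z$ be the edge set of at most $K$ reduced paths of length at most $\ell$ with labels in $\mathcal L$. Then*
$$(1-d-\varepsilon)\ell|W|\le|E(W)|-(1-\theta)|E(W)\cap Z|,\tag{1}$$
$$(\beta-\varepsilon)\ell|W|\le\tfrac12|\partial W\setminus Z|+(\theta-\tfrac12)|\partial W\cap Z|.\tag{2}$$
*For $\theta=h$ and $\varepsilon=\tau$ we also have*
$$\tau|\partial W|\le|\partial W\setminus Z|.\tag{3}$$

*Proof.* Cut the attaching paths and the given paths into boundedly many subpaths shorter than $\beta\ell/2$. By the girth bound, these are simple and any two have connected or empty intersection. Cut again at every vertex that is an endpoint of a subpath or of such an intersection. Now two segments that share an edge coincide. Lemma 1, with $N$ bounded, gives (1).

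An edge of $E(W)\setminus\partial W$ carries at least two sides, so $|E(W)|\le(\ell|W|+|\partial W|)/2$. This gives (2). Then (3) follows from (2) and $|\partial W|\le\ell|W|$. $\square$

**Lemma 3.** *There are $\eta_*>0$ and $C$ such that for each $(h,\eta_*)$-thin language $\mathcal L$ the following holds a.a.s. If $p$ is a reduced path in $\mathcal C$ whose subwords of length at most $\ell$ all lie in $\mathcal L$, then $|p|\le C\|p\|$.*

*Proof.* By (Q2), it suffices to prove $|p|\le(1+1/\tau)\|p\|$ when $|p|$ is at most a fixed multiple of $\ell$. Apply (3) with $Z=p$. First, $p$ has no simple closed subpath, so it is simple. Next, if $\gamma$ is a geodesic with the same endpoints, then $|p|-|\gamma|\le|p+\gamma|\le|\gamma|/\tau$. $\square$

Call a connected graph *narrow* if it has rank less than $\rho$, or if it has rank $\rho$, no leaves and at least $M_0$ edges. The constant $M_0$ is fixed by the next lemma.

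**Lemma 4.** *If $M_0$ is large enough, a narrow graph $\Theta$ has at most $Ce(\Theta)^2q^{hn}$ reduced paths of each length $n\ge1$.*

*Proof.* In a connected graph of rank $k$ without leaves, all degrees are at most $2k$. If $b_1(\Theta)<\rho$, a reduced path is determined by its endpoints and its portion in the core. In the core it has at most $2\rho-3$ continuations at each step.

Otherwise, remove a maximal arc of length at least $M_0/3\rho$. If this creates a leaf, also remove the maximal arc ending there. What remains has degrees at most $2\rho-2$. A reduced path of length $n$ enters or leaves the removed arcs $O(1+n/M_0)$ times, and has at most $2\rho-3$ continuations at all other times. Recording these special times and the choices made there adds an exponential rate that tends to $0$ as $M_0\to\infty$. Since $2\rho-3<q^h$, the bound follows. $\square$

Let $\mathcal L_0$ consist of the labels of reduced paths in narrow graphs with at most $M_0$ edges. It has at most $Cq^{hn}$ words of length $n$. Let $\mathcal L_1$ consist of

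- the labels of reduced paths in narrow graphs with at most $s$ edges, and
- all concatenations of at most $\eta_0\ell$ words of $\mathcal L_0$.

There are $\exp O(s\log s)=q^{o(\ell)}$ such graphs. So $\mathcal L_1$ is $(h,\eta_*)$-thin for a small constant $\eta_0>0$, which we now fix. Call a reduced path in $\mathcal C$ *cheap* if all its subwords of length at most $\ell$ lie in $\mathcal L_1$. By Lemma 3, a.a.s.
$$|p|\le C\|p\|\quad\text{for every cheap path }p.\tag{4}$$

## 4. Folding

Call a complex *tame* if every connected subgraph with at most $s$ edges has rank less than $\rho$.

**Lemma 5.** *Fix $K$. A.a.s. every tame reduced complex $X$ with $|X|\le K$ and $b_1(X^{(1)})\le K+\rho$ has at least $\tau\ell|X|$ free edges.*

*Proof.* We may assume that $X$ is the union of its faces, so it has no leaves. Its branch vertices and the base vertices of its faces cut $X^{(1)}$ into boundedly many arcs. Let $X_0$ be the union of those of length at most $\sqrt\ell$, and call the others long. Then $e(X_0)\le s$, so the components of $X_0$ have rank less than $\rho$.

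Cut the attaching paths into traversals of long arcs and maximal subpaths in $X_0$. There are $O(\sqrt\ell)$ segments. Put the traversals of each long arc in one class, and each remaining segment in its own class.

Apply Lemma 1 with $\theta=h$ and $\varepsilon=\tau$ to the language of reduced paths in $X_0$. By Lemma 4, $D$ is polynomial in $\ell$. The probability bound in Lemma 1 allows a union over the $q^{o(\ell)}$ possibilities for $X_0$.

A long arc traversed once consists of free edges. Every other class has weight at most $h$ times the total length of its segments, because $h>1/2$. So
$$(1-d-\tau)\ell|X|\le\#\{\text{free edges}\}+h\ell|X|.\qquad\square$$

A *collapse* removes a face together with one of its free edges. A complex is *collapsible* if collapses reduce it to a graph. Call it *$t$-collapsible* if its faces can be ordered $f_1,f_2,\dots$ so that each $f_i$ has at least $t$ edges that are free in $f_1\cup\dots\cup f_i$. Applying Lemma 5 to subcomplexes shows that the complexes in that lemma are $\tau\ell$-collapsible.

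The *folding* $\overline X$ of $X$ is obtained by folding the 1-skeleton completely, and then identifying faces that have the same type and attaching path. It is reduced, it does not depend on the order of the folds, and $\pi_1X\to\pi_1\overline X$ is onto.

Let $\psi:F_j\to G$ be a homomorphism with $j\le\rho$. A connected complex $X$ *carries* $\psi$ if, up to conjugation, $\psi$ is a surjection $F_j\to\pi_1X$ followed by the natural map $\pi_1X\to G$. This property is preserved by folds, by collapses and by inverses of collapses. Call $\psi$ *exceptional* if it is carried by a graph of rank $\rho$ with at most $s$ edges. This can happen only if $j=\rho$.

**Proposition 6.** *Fix $K$. A.a.s. the following holds. If $\psi$ is not exceptional and is carried by a collapsible complex $X$ with $|X|\le K$, then $\overline X$ is tame, and hence collapsible.*

*Proof.* We first observe:

$(*)$ *An $(s+1)$-collapsible complex carrying $\psi$ is tame.*

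Indeed, let $\Theta$ be a connected subgraph with at most $s$ edges. We can collapse the complex to a graph that contains $\Theta$, and this graph has rank at most $\rho$. If $b_1(\Theta)\ge\rho$, then $\Theta$ is a deformation retract of it, so $\psi$ is exceptional. This proves $(*)$.

We induct on $n=|X|$. The case $n=0$ follows from $(*)$. All 1-skeleta below have rank at most $n+\rho$, as Lemma 5 requires.

Let $X'$ be the result of the first collapse of $X$, which removes a face $f$. By induction $\overline{X'}$ is tame. Form $Y_0$ by wedging a new disc of the type of $f$ onto $\overline{X'}$, at the image of the base vertex of $f$. Then $Y_0$ is reduced and carries $\psi$. It is tame because $\ell>s$. Folding the boundary of the new disc onto the surviving part of the attaching path of $f$ shows that $\overline{Y_0}=\overline X$.

Now perform folds $Y_0\to Y_1\to\cdots$ one at a time, keeping all faces. Suppose that $Y_t$ is tame and reduced. By Lemma 5 it is $\tau\ell$-collapsible. One fold affects only two edges, so $Y_{t+1}$ is $(\tau\ell-2)$-collapsible. By $(*)$ it is tame. If all the $Y_t$ are reduced, the last one is $\overline X$, and we are done.

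Otherwise let $Y$ be the first one that is not reduced. It is still collapsible. It has two faces $g_1,g_2$ of the same type that share an edge in the same position. Let $Y'$ be the result of its first collapse, which removes a face $g$ and an edge $e$. There are two cases.

Suppose $g\in\{g_1,g_2\}$, say $g=g_1$. In the folded complex $\overline{Y'}$, the path $\partial g\setminus e$ coincides with the corresponding part of $\partial g_2$. Thus $\overline Y=\overline{Y'}$, which is tame by induction.

Suppose instead that $g_1$ and $g_2$ both lie in $Y'$. Then $\overline{Y'}$ has at most $n-2$ faces, and it is collapsible by induction. Reattaching $e$ and $g$ gives a collapsible complex with at most $n-1$ faces. It carries $\psi$ and has folding $\overline X$, so induction applies again. $\square$

## 5. Free subgroups and rank

Call $\psi:F_j\to G$, with $j\le\rho$, *admissible* if it is not exceptional and its image has rank $j$. We show that admissible maps are injective, first when the generators have length $O(\ell)$.

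**Proposition 7.** *For every $M\geq1$ there is $T=T(M)$ such that the following holds a.a.s. Let $\Gamma$ be a connected graph with $e(\Gamma)\le M\ell$ for which $\psi:\pi_1\Gamma\to G$ is admissible. Then $\psi$ is injective. Moreover, for every path $p$ in $\Gamma$, every geodesic of $\mathcal C$ joining the endpoints of $p$ lies within $T\ell$ of $p$.*

*Proof.* An *expansion* of $\Gamma$ is a complex that reduces to $\Gamma$ by collapses and removals of leaves. Call $p$ *$n$-fillable* if there is an expansion $Z$ with $|Z|\le n$ such that, in $\overline Z$, the path $p$ is homotopic relative to its endpoints to a path whose label is geodesic in $G$.

For a large integer $L$ put
$$k=1+\Big\lceil\frac2\tau\ln\frac{M+L}\tau\Big\rceil,\quad K_1=(M+L)(3/\tau)^k,\quad K=2K_1+\frac{3L}\beta,\quad T=3k+1+2\delta_0.$$
Since $k=O(\log L)$, we can fix $L\ge100T$. We use Lemma 5 and Proposition 6 with this $K$.

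**Claim.** *If $\|p\|\le L\ell$ and $p$ is $K$-fillable, then $p$ is $K_1$-fillable, and some geodesic joining its endpoints lies within $(3k+1)\ell$ of $p$.*

Let $Z$ and a geodesic word $w$ witness that $p$ is $K$-fillable. By Proposition 6, $\overline Z$ is tame. Let $\Gamma_0$ be $\Gamma$ with a new segment labelled $w$ attached at the initial vertex of $p$. It maps to $\overline Z$ and has at most $(M+L)\ell$ edges. Collapse $\overline Z$ through free edges outside the image of $\Gamma_0$ for as long as possible. By Lemma 5, the remaining complex $X_0$ has at most $(M+L)/\tau$ faces.

We now construct maps $\Gamma_i\to X_i$ in rounds. By Lemma 5, at least $\tau|X_i|/2$ faces of $X_i$ have at least $\tau\ell/2$ free edges. In each such face, choose a free edge with the fewest preimages in $\Gamma_i$. The chosen edges have at most $2e(\Gamma_i)/\tau\ell$ preimages in total. Collapse through all of them to get $X_{i+1}$. Replace each preimage by a new path of length $\ell-1$ that goes around the collapsed face, to get $\Gamma_{i+1}$. Then
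$$|X_{i+1}|\le(1-\tau/2)|X_i|,\qquad e(\Gamma_{i+1})\le(3/\tau)e(\Gamma_i).$$
So $X_k$ is a graph, and at most $K_1$ replacements have been made.

Record each replacement by attaching a face along the replaced edge and its new path. This builds an expansion $Z'$ of $\Gamma$ with $|Z'|\le K_1$. In $Z'$, the paths $p$ and $w$ are homotopic to paths $p'$ and $w'$ in $\Gamma_k$. Their images are homotopic in the graph $X_k$, so their labels are freely equal. Hence they are homotopic in $\overline{Z'}$, and $p$ is $K_1$-fillable.

In $\mathcal C$, the path $p'$ lies within $k\ell$ of $p$, and $w'$ lies within $k\ell$ of $w$. Their common free reduction lies in both of them and joins the endpoints of $w$. A path that joins the endpoints of a geodesic and stays within $k\ell$ of it passes within $2k\ell+1$ of each of its points. This proves the claim.

We now prove the following by induction on $|p|$.

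1. If $\|p\|\le L\ell$, then $p$ is $K_1$-fillable.
2. Every geodesic $\gamma$ joining the endpoints of $p$ lies within $T\ell$ of $p$.

Both are clear for $|p|\le1$. For longer $p$, apply statement 2 to $p$ without its last edge. By slimness of triangles, $\gamma$ lies within $2T\ell$ of $p$.

For statement 1, write $p=p_1p_2$ with both parts shorter than $p$ and $\|p_i\|\le L\ell$. If $\|p\|<L\ell$, do this by splitting off the last edge. If $\|p\|=L\ell$, split at a vertex within $2T\ell$ of a middle vertex of $\gamma$.

Take expansions $Z_i$ and geodesic words $w_i$ witnessing that $p_i$ is $K_1$-fillable. Let $w$ be the label of $\gamma$. By (Q1), $w_1w_2w^{-1}$ is a product of at most $3L/\beta$ conjugates $uru^{-1}$ with $r\in R^{\pm1}$. Glue $Z_1$ and $Z_2$ along $\Gamma$. At the initial vertex of $p$, attach a segment labelled $w$ and, for each conjugate, a segment labelled $u$ ending in a disc. This expansion shows that $p$ is $K$-fillable. The claim now gives statement 1.

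For statement 2, let $y$ be a vertex of $\gamma$. Let $y_\pm$ be the vertices of $\gamma$ at distance $10T\ell$ on either side of $y$, or the endpoints of $\gamma$ if these are nearer. Choose $z_\pm\in p$ within $2T\ell$ of $y_\pm$, taking $z_\pm=y_\pm$ at an endpoint.

Then $\mathrm{dist}(z_-,z_+)\le L\ell$. By statement 1 and the claim, some geodesic $[z_-,z_+]$ lies within $(3k+1)\ell$ of $p$. In the quadrilateral $y_-y_+z_+z_-$, each side $[y_\pm,z_\pm]$ is either degenerate or at distance at least $8T\ell$ from $y$. So $y$ is within $2\delta$ of $[z_-,z_+]$, and statement 2 follows.

Finally, let $p$ be a loop in $\Gamma$ that is trivial in $G$. By statement 1 it is null-homotopic in some $\overline Z$. By Proposition 6, $\pi_1\overline Z$ is free. It is a quotient of $\pi_1\Gamma\cong F_j$ and maps onto a group of rank $j$, so it has rank $j$. Free groups of finite rank are Hopfian, so $\pi_1\Gamma\to\pi_1\overline Z$ is an isomorphism. Thus $p$ is trivial in $\pi_1\Gamma$. $\square$

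**Proposition 8.** *A.a.s. every admissible $\psi:F_j\to G$ is injective and has quasiconvex image.*

*Proof.* By (Q1) we may assume $j\ge2$. Choose a graph $\Gamma$ carrying $\psi$ with as few edges as possible. It is folded, has rank $j$, and has no leaves. Minimality also gives:

$(\dagger)$ *If an arc $\alpha$ is a subpath of a path $p$ that crosses each edge of $\alpha$ exactly once, then $|\alpha|\le\|p\|$.*

Indeed, join the endpoints of $p$ by a new path whose label is a geodesic word for $p$, and delete the interior of $\alpha$. The new graph still carries $\psi$. In particular, arcs are geodesics.

Put $L_0=4\delta_0$ and $L_{i+1}=L_i+4T(3\rho L_i)+40\delta_0$. There are fewer than $3\rho$ maximal arcs, so for some $i\le3\rho$ none has length in $(L_i\ell,L_{i+1}\ell]$. Put $T=T(3\rho L_i)$, and call a maximal arc *long* if its length exceeds $L_{i+1}\ell$.

Removing the interiors of the long arcs leaves components $\Gamma_v$ with at most $3\rho L_i\ell$ edges. Each $\pi_1\Gamma_v$ is a free factor of $\pi_1\Gamma$, so the restriction of $\psi$ to it is admissible. Thus Proposition 7 applies to each $\Gamma_v$.

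Mark a middle vertex on each long arc. Consider a reduced path, lifted to $\mathcal C$, with successive marked vertices $x_0,x_1,\dots$. Between $x_n$ and $x_{n+1}$ it has the form $\alpha\sigma\alpha'$, where $\alpha,\alpha'$ are halves of long arcs and $\sigma$ lies in some $\Gamma_v$. Let $y\in\alpha$ be at distance $10\delta$ from $x_n$. The part $\alpha_0$ of $\alpha$ after $y$ is longer than $2T\ell+6\delta$.

We claim that $y$ is within $2\delta$ of $[x_n,x_{n+1}]$. If not, it is within $2\delta$ either of a geodesic joining the endpoints of $\sigma$, or of a vertex $y'\in\alpha'$. In the first case $y$ is within $T\ell+2\delta$ of $\sigma$, contradicting $(\dagger)$ for $\alpha_0$. The second case also contradicts $(\dagger)$, unless $\alpha'$ is the reverse of $\alpha$ in $\Gamma$.

In that remaining case, $\sigma$ is a nontrivial reduced loop in $\Gamma_v$. So the element $g\in G$ taking its initial vertex $z$ to its terminal vertex is nontrivial. By $(\dagger)$, applied to the subpath from $y$ to $y'$, we have $\mathrm{dist}(y',gy)\le2\delta$. Hence $\mathrm{dist}(y,gy)\le4\delta$.

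Apply Proposition 7 to a circle labelled by $[y,gy]$. It shows that $[y,g^Ny]$ lies within $T\ell+4\delta$ of $\langle g\rangle y$. Also $[z,g^Nz]$ lies within $T\ell$ of $\sigma^N$. Since $g$ has infinite order, these two geodesics come within $2\delta$ of each other for large $N$. Translating by a power of $g$, we find that $y$ is within $2T\ell+6\delta$ of the bi-infinite path $\sigma^\infty$. This contradicts $(\dagger)$ for $\alpha_0$, and the claim is proved.

The claim gives $(y|x_{n+1})_{x_n}\ge8\delta$, and so $\mathrm{dist}(x_n,x_{n+1})\ge8\delta$. Symmetrically, $(y^-|x_{n-1})_{x_n}\ge8\delta$, where $y^-$ is the vertex $10\delta$ before $x_n$. Since $(y^-|y)_{x_n}=0$, hyperbolicity gives $(x_{n-1}|x_{n+1})_{x_n}\le2\delta$.

It follows by induction that $(x_0|x_{n+1})_{x_n}\le3\delta$: the previous step gives $(x_0|x_{n-1})_{x_n}\ge5\delta$, and we apply hyperbolicity once more. Therefore
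$$\mathrm{dist}(x_0,x_N)\ge\tfrac14\sum_{n<N}\mathrm{dist}(x_n,x_{n+1}).$$

By Proposition 7, each $\pi_1\Gamma_v$ embeds quasiconvexly, so it is undistorted. Combining this with the last inequality, every cyclically reduced loop $p$ in $\Gamma$ has stable translation length at least $c'|p|$ in $\mathcal C$, for some $c'=c'(G,\Gamma)>0$. Every reduced path extends to such a loop by adding a number of edges bounded in terms of $\Gamma$. So $\psi$ is an injective quasi-isometric embedding. $\square$

**Corollary 9.** *A.a.s. the following holds. If $\psi:F_\rho\to G$ is not injective and its image has rank $\rho$, then $\psi$ lifts to an injection $F_\rho\to F$ whose image has a core graph with fewer than $M_0$ edges.*

*Proof.* By Proposition 8, $\psi$ is exceptional. Take a graph with at most $s$ edges carrying it, fold it, and remove leaves. The result $\Theta$ has rank $\rho$, so $F_\rho\to\pi_1\Theta$ is an isomorphism. If $e(\Theta)\ge M_0$, then all reduced paths in $\Theta$ are cheap, and $\psi$ is injective by (4). $\square$

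**Proof of Theorem A.** A subgroup of rank $j<\rho$ is the image of an admissible map, so it is free and quasiconvex. The group $G$ is not free, because its Euler characteristic is $1-m+|R|>1$. So its rank is at least $\rho$. The bound on Nielsen classes follows from Corollary 9.

For the upper bound on the rank we argue as in [T2]. Let $B\subset A$ with $|B|=\rho$, and let $a\in A\setminus B$. At least $\ell(2\rho-1)^{\ell-1}$ words of length $\ell$ are cyclic permutations of a word $aw$ with $w\in F(B)$ reduced. Since $2\rho-1\ge q^{1-d}$, the number of relators of this form is binomial with mean at least $c\ell$. So a.a.s. every such $B$ generates $G$. $\square$

## 6. Growth

We first show that finite graphs immersed in $\mathcal C$ are nearly forests. We then transfer this property to arbitrary generating sets.

**Lemma 10.** *Fix $K$ and put $C_0=1+1/\beta$. A.a.s., for every connected subgraph $Y_0\subset\mathcal C$ with $e(Y_0)\le K\ell$, the union of all geodesics between vertices of $Y_0$ has at most $C_0e(Y_0)$ edges.*

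*Proof.* Add the geodesics one at a time. We maintain a set of faces $W$, and a graph $Y$ containing $Y_0$, $E(W)$ and the geodesics added so far, such that
$$e(Y)\le e(Y_0)+\ell|W|/2.\tag{5}$$
As long as $|W|\le4K/\beta$, inequality (1) with $Z=\emptyset$ and $\varepsilon=\beta/2$ combines with (5) to give $\ell|W|\le2e(Y_0)/\beta$. Hence $|W|\le2K/\beta$ and $e(Y)\le C_0e(Y_0)$.

Close the next geodesic $\gamma$ by a shortest path in $Y_0$, and fill this loop mod $2$ with at most $2K/\beta$ faces. Let $W'$ consist of those that are not in $W$. Then $\partial W'=\gamma+z$, where $z$ is a chain in $Y$ with the same boundary as $\gamma$. Since $\gamma$ is geodesic, $|z\setminus\gamma|\ge|\gamma\setminus z|$.

Add $\gamma$ and $E(W')$ to $Y$, and add $W'$ to $W$. The new edges on $\gamma$ lie in $\gamma\setminus z$. The new edges off $\gamma$ are not in $\partial W'$, so each carries at least two sides of $W'$. Thus
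$$\ell|W'|\ge2\,\#\{\text{new edges off }\gamma\}+|\gamma\setminus z|+|z\setminus\gamma|\ge2\,\#\{\text{new edges}\}.$$
So both (5) and the bound $|W|\le4K/\beta$ persist. $\square$

**Proposition 11.** *A.a.s. every finite graph $\Delta$ immersed in $\mathcal C$ satisfies $b_1(\Delta)\le Ce(\Delta)/\ell$.*

*Proof.* Fix a geodesic spanning tree of $\mathcal C$ rooted at $1$. The *height* of a vertex is its distance from $1$. We first show that a reduced path $u$ with $|u|\le\beta\ell/10$ has boundedly many edges outside the tree.

Let $H$ be the height of the initial vertex of $u$. From each vertex of $u$, follow the tree down to height $\max\{0,H-L\ell\}$, where $L\geq2$ is an integer constant. Call these paths *rays*. By hyperbolicity their lower endpoints are pairwise within $C_1\ell$, with $C_1$ independent of $L$.

Suppose $n\ge2$ rays have distinct lower endpoints. They are disjoint and have length at least $(L-1)\ell$. Their endpoints lie in a connected graph with at most $(L+2+nC_1)\ell$ edges, made of $u$, one ray, and paths joining the lower endpoints. Lemma 10 gives
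$$n(L-1)\le C_0(L+2+nC_1).$$
Fix $n>C_0$, and then fix $L$ so large that this inequality fails. Then there are fewer than $n$ lower endpoints. By Lemma 10 again, all the rays together have $O(\ell)$ edges.

Now take the rays from the initial vertices of the non-tree edges of $u$, and keep their first $\lfloor\beta\ell/4\rfloor$ steps. These segments are disjoint. Otherwise there would be a closed path shorter than $\beta\ell$ that crosses some non-tree edge exactly once. At most one segment stops early at the root. So their number is bounded by a constant $C_2$.

Next we show that a nonempty $\Delta$ with all degrees at least $2$ has an arc of length at least $c\ell$. Suppose not. Walk in $\Delta$ without backtracking, and call a step *up*, *down* or *non-tree* according to its image in $\mathcal C$. At a vertex of degree at least $3$ we can always avoid stepping down, and we do so. Each run of down steps is then an arc, and it cannot directly follow an up step.

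Among $\lfloor\beta\ell/10\rfloor$ consecutive steps, at most $C_2+(C_2+1)c\ell$ are therefore not up steps. For small $c$ the height tends to infinity, which is impossible because $\Delta$ is finite.

Finally, dismantle any $\Delta$ by removing isolated vertices, leaves, and arcs of length at least $c\ell$. Only the last operation lowers $b_1$, and by at most $1$. $\square$

**Lemma 12.** *Let $\Theta$ be a connected graph of rank $\rho$ with $e(\Theta)\ge M_0$, in which at least two different labels leave each vertex. Suppose that $\pi_1\Theta\to F$ is injective and that its image has a core graph with fewer than $M_0$ edges. Then every reduced word read in $\Theta$ lies in $\mathcal L_0$.*

*Proof.* Each fold preserves the rank and the condition on labels, and removes one edge. The folds end at the core graph. So they pass through a narrow graph with exactly $M_0$ edges, and the word can be read there. $\square$

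**Proof of Theorem B.** The upper bound follows from Theorem A. Let $S=\{g_1,g_2,\dots\}$ generate a non-free subgroup, which has rank at least $\rho$. Let $i$ be least such that $\langle g_1,\dots,g_i\rangle$ has rank at least $\rho$. Then $H=\langle g_1,\dots,g_{i-1}\rangle$ has rank $\rho-1$ and is free.

Choose $t_1,\dots,t_{\rho-1}$ among $g_1,\dots,g_{i-1}$ that are independent in the abelianization of $H$. They freely generate a subgroup of $H$. Put $t_\rho=g_i$. Let $\mathcal T$ be the graph with vertex set $G$ and edges $g\to gt_j$. We show that every finite subgraph $\Omega\subset\mathcal T$ satisfies
$$b_1(\Omega)\le\varepsilon\,e(\Omega),\qquad\text{where }\varepsilon=C\ell^{-1/2}.\tag{6}$$

Consider the map $H*\mathbb Z\to G$ that sends the new generator to $t_\rho$. If it is injective, $\mathcal T$ is a forest. Otherwise Corollary 9 lifts it to an injection into $F$. After conjugating $S$, we may assume that the base vertex lies in the core graph of the lift of $H$. The lifts $w_1,\dots,w_\rho$ of the $t_j$ freely generate a subgroup of $F$.

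All the $w_j$ lie in $\mathcal L_0$. To see this, wedge the core graph of the lift of $H$ with a circle labelled $w_\rho$. If the wedge has at least $M_0$ edges, Lemma 12 applies. If not, both summands are narrow graphs with fewer than $M_0$ edges.

We may assume that $\Omega$ is connected and has an edge. Replace its edges by paths labelled by the $w_j$, and fold. The result $\Delta$ immerses in $\mathcal C$. Since $\pi_1\Omega$ injects into $F$, we have $b_1(\Delta)=b_1(\Omega)$.

Cut $\Delta$ into *pieces* at its branch vertices and at the images of the vertices of $\Omega$. Every leaf of $\Delta$ is such an image. An Euler characteristic count then shows that the number $n$ of pieces is at most $7e(\Omega)$. The label of each piece is a subword of some $w_j^{\pm1}$, so it lies in $\mathcal L_0$.

Call a piece *short* if its length is at most $\sqrt\ell$. By Proposition 11, the union of the short pieces has rank $O(n/\sqrt\ell)$. Delete that many short pieces to make this union a forest. Its degrees are at most $2m$. So by deleting $O(n/\sqrt\ell)$ more pieces, we can cut it into trees with at most $\eta_0\sqrt\ell/2$ pieces each.

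In what remains of $\Delta$, a reduced path of length at most $\ell$ meets at most $\sqrt\ell+2$ pieces that are not short. It therefore meets at most $\eta_0\ell$ pieces in all, counted with repetition. So every reduced path in what remains is cheap, and by (4) none is closed. Hence $b_1(\Delta)=O(n/\sqrt\ell)$, which proves (6).

By (6), any $v$ vertices of $\mathcal T$ span at most $v/(1-\varepsilon)$ edges. So at least $2\rho|V|-|V|/(1-\varepsilon)$ edges meet $V$. All of them are spanned by $V\cup VS^{\pm1}$. Hence
$$|V\cup VS^{\pm1}|\ge(2\rho-1-2\rho\varepsilon)|V|.$$
Applying this to balls gives the lower bound on $\omega(G)$. $\square$

The same computation applied directly to Proposition 11 gives $\omega(G,A)\ge2m-1-C/\ell$, a quantitative form of Ollivier's theorem.

## 7. Rigidity

We now prove Theorem C. Primes denote objects attached to $G'$. *Bounded* means bounded in terms of $m,d,m',d'$. We impose finitely many a.a.s. conditions, each involving only one of the two presentations. These define $\mathcal P_\ell$ and $\mathcal P'_{\ell'}$, which we take to be empty for small lengths.

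Let $\phi:G\to G'$ be an isomorphism. By Theorem A, $\rho=\rho'$. Comparing Euler characteristics gives $|R|-m=|R'|-m'$. In particular $\ell/\ell'$ is bounded away from $0$ and $\infty$.

### Step 1. Any $\rho$ generators have bounded images up to conjugation

This step uses bounded cancellation along a random word, much as in [K].

Let $B\subset A$ with $|B|=\rho$. A.a.s. there is a nonempty cyclically reduced word $x\in F(B)$, trivial in $G$, with the following property:

$(\ddagger)$ *For each cyclically reduced $g\in F(B)$ of length $1$ or $2$, every subword of $x^\infty$ of length $n\ge\sqrt\ell$ contains at least $cn$ disjoint copies of $g^{12\rho}$.*

If $B=A$, take $x=r_1$. Otherwise fix $a\in A\setminus B$, and take the first two relators that are cyclic permutations of words $aw_1,aw_2$ with $w_i\in F(B)$. The $w_i$ are independent uniform reduced words. Let $x$ be the cyclic reduction of $w_1w_2^{-1}$; a.a.s. at most $\log^2\ell$ letters cancel. In both cases $(\ddagger)$ follows from exponential concentration for finite Markov chains and a union bound.

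Since $B$ generates $G$, Corollary 9 lifts $\phi|_{F(B)}$ to an injection $\psi:F(B)\to F'$. Conjugate $\psi$ so as to minimize $\Lambda=\sum_b|\psi(b)|$. We show that $\Lambda$ is bounded.

Suppose $\Lambda\ge M_0'$. By minimality, the words $\psi(b)^{\pm1}$ do not all begin with the same letter. Lemma 12, applied to the rose with petals $\psi(b)$, shows that they all lie in $\mathcal L_0'$.

Let $D$ be the largest translation length of $\psi(g)$ in the Cayley tree of $F'$, over all $g$ of length at most $2$. The axes of any two $\psi(b)$ are at distance at most $D/2$. By Helly's property, some vertex is within $D$ of all these axes. So $\Lambda\le3\rho D$, and for a maximizing $g$ we have $|\psi(g^{12\rho})|\ge4\Lambda$.

Let $(x_t)_{t\in\mathbb Z}$ be the vertices along the line $x^\infty$. Let $\pi(t)$ be the coordinate of the projection of $\psi(x_t)$ to the oriented axis of $\psi(x)$. By (Q3), each $\psi(x_t)$ is within $\Lambda$ of this axis, and $\pi(t')\ge\pi(t)-\Lambda$ whenever $t'\ge t$. Each copy of $g^{12\rho}$ therefore increases $\pi$ by at least $2\Lambda$, while each gap between copies decreases it by at most $\Lambda$. By $(\ddagger)$,
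$$\pi(t+n)-\pi(t)\ge(cn-1)\Lambda\qquad(n\ge\sqrt\ell).$$

So a segment of the axis of length $\ell'$ contains $O(\sqrt\ell+\ell'/\Lambda)$ of the points $\pi(t)$. Between consecutive such points, the axis reads a subword of some $\psi(b)^{\pm1}$. If $\Lambda$ exceeds a suitable constant, the image of the axis in $\mathcal C'$ is thus cheap. This contradicts (4), because $\psi(x)$ is trivial in $G'$.

### Step 2. The isomorphism lifts to a bounded isomorphism of free groups

A *periodic line* is a bi-infinite path labelled $u^\infty$, where $u$ is cyclically reduced and of bounded length. For any fixed bounds, the following hold a.a.s. in each Cayley graph.

**(i)** *A closed path made of boundedly many bounded paths and subpaths of periodic lines has freely trivial label.*

Its free reduction has the same form. Such words form a language of polynomial growth, so Lemma 3 applies.

**(ii)** *Two periodic lines at finite Hausdorff distance coincide.*

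By Lemma 3 and (Q2), they are embedded quasigeodesics within $C\ell$ of each other. Take a segment of length $L\ell$ of the first line. Close it up using two paths of length at most $C\ell$ and a segment of the second line. By (3), the resulting cycle mod $2$ has at most $2C\ell/\tau$ edges. If $L>2C+2C/\tau$, the two segments must share an edge. So every segment of length $L\ell$ of the first line meets the second. By (i), the lines agree between meeting points.

An element $g\ne1$ that moves a vertex $y$ by a bounded amount translates a periodic line passing boundedly close to $y$. By (ii) this line is unique. Call it the *axis* of $g$.

**(iii)** *If non-commuting elements $g_1,g_2$ both move $y$ and $y'$ by bounded amounts, then $\mathrm{dist}(y,y')$ is bounded.*

Both axes pass close to $y$ and to $y'$. By (i), they overlap along the stretch between these points, apart from bounded ends. Periodic lines with a sufficiently long overlap coincide. In that case $g_1$ and $g_2$ would translate the same line, and so would commute.

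By Step 1, for each pair $i\neq j$ there is a vertex $y_{ij}$ moved boundedly by both $\phi(a_i)$ and $\phi(a_j)$. For $j\ge3$, the axes of $\phi(a_1),\phi(a_2),\phi(a_j)$ form a triangle with bounded gaps near $y_{12},y_{1j},y_{2j}$. By (i) this triangle lifts to the Cayley tree. Its centre is thus boundedly close to all three axes. By (iii) the centre is boundedly close to $y_{12}$, because $a_1$ and $a_2$ do not commute.

Hence every $\phi(a_j)$ moves $y_{12}$ boundedly. After a conjugation, $\phi$ lifts to a homomorphism $\Psi:F\to F'$ sending generators to words of bounded length.

By symmetry, some vertex $y$ of $\mathcal C$ is moved boundedly by every $\phi^{-1}(a')$. It is then moved boundedly by every $a\in A$, so by (iii) it is boundedly close to $1$. Thus $\phi^{-1}$ also has a bounded lift. By the girth bound, the two lifts are mutually inverse.

So $m=m'$. Identifying $F'$ with $F$, we find that $\Psi$ belongs to a fixed finite subset of $\mathrm{Aut}(F)$. Also $|R|=|R'|$, so $d\ell=d'\ell'+o(1)$.

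### Step 3. The lift is a relabelling up to conjugation

By symmetry we may assume $\beta\ell\le\beta'\ell'$. Put $\lambda=\lambda(\Psi)$. Fix a small $\varepsilon>0$, and then a large $n$. By (Q4), we can choose $\lceil q^{(1-d+\varepsilon)n}\rceil$ reduced words $b$ of length $n$, called *blocks*, such that:

- each block begins and ends with $a_1$ and contains every generator;
- each block satisfies $\big||\Psi(b)|-\lambda n\big|\le\varepsilon n$.

At least $cq^{(1-d+\varepsilon)\ell}$ words of length $\ell$ consist of $\lfloor\ell/n\rfloor$ blocks followed by a power of $a_1$. So a.a.s. some relator $r$ of $G$ has this form.

By (Q3), for large $n$ each block contributes at least $(\lambda-2\varepsilon)n$ letters to the reduced word $\Psi(r)$. So a subword of $\Psi(r)$ of length $t$ is determined by $t/((\lambda-2\varepsilon)n)+O(1)$ blocks and bounded extra data. These subwords therefore lie in a fixed language with $O(q^{\theta t})$ words of length $t$, where
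$$\theta=\frac{1-d+2\varepsilon}{\lambda-2\varepsilon}\le1.$$

The word $\Psi(r)$ labels a reduced closed path in $\mathcal C'$ of length at most $(\lambda+2\varepsilon)\ell$. Take a simple closed subpath $z$, and write $z=\partial W$. Here $W\ne\emptyset$, and $|W|$ is bounded independently of $\varepsilon$. Inequality (2) in $G'$ gives
$$(\beta'-\varepsilon)\ell'|W|\le(\theta-\tfrac12)|z|.\tag{7}$$
In particular $\theta>1/2$. Substituting the bound on $|z|$, we get
$$\beta\ell|W|\le\beta'\ell'|W|\le\Big(\beta-\frac{\lambda-1}2+O(\varepsilon)\Big)\ell.$$

There are finitely many possible values of $\lambda$, all at least $1$. So for small enough $\varepsilon$ we conclude that
$$\lambda=1,\qquad|W|=1,\qquad\beta'\ell'=(\beta+O(\varepsilon))\ell.$$
By (Q4), $\Psi$ is a relabelling followed by a conjugation. Dividing the last equation by $d\ell=d'\ell'+o(1)$ gives $1/d'=1/d+O(\varepsilon)$. Since $d$ and $d'$ were fixed before $\varepsilon$, we get $d=d'$. Then $|R|=|R'|$ gives $\ell=\ell'$.

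### Step 4. There are no outer automorphisms

Take $G'=G$. It remains to show that a relabelling $\sigma$ inducing an automorphism of $G$ is the identity.

Apply Step 3 with $\Psi=\sigma$. By (7), $|z|\ge(1-O(\varepsilon))\ell$. The rest of the cyclic word $\sigma(r)$ labels a reduced closed path shorter than the girth, so it is empty. Thus $z$ is a simple cycle of length $\ell$, and it is the boundary of a single face. So $\sigma(r)$ is a cyclic permutation of a relator or of the inverse of a relator.

The probability that $\sigma(r_i)$ is a cyclic permutation of $r_j^{\pm1}$ for some $i\ne j$ is $O(\ell q^{(2d-1)\ell})$. Next, consider words that $\sigma$ sends to a nontrivial rotation of themselves, or to a rotation of their inverse. Such a word is determined by the rotation and by at most $\ell/2+1$ consecutive letters. The probability that some relator is such a word is therefore $O(\ell q^{(d-1/2)\ell})$.

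Both probabilities tend to $0$. So a.a.s. $\sigma(r)=r$ letter by letter. Since $r$ contains every generator, $\sigma$ is the identity. This proves Theorem C. $\square$
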